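\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{propositionalpha}[theoremalpha]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\Bl{\operatorname{Bl}}
\def\Ker{\operatorname{Ker}}
\def\sm{\smallsetminus}

\begin{document}

\title{The unknotting number filtration of the topological knot concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that knots of bounded unknotting number, bridge number, braid index or tunnel number do not generate the topological knot concordance group, even when all fibered knots are added. The quotient contains an infinite rank subgroup represented by $n$-solvable knots for every $n$, and every graded quotient of the filtration by unknotting number has infinite rank. The proof compares Cheeger-Gromov $\rho$-invariants at two depths of a localized derived series.
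\end{abstract}

\maketitle

\section{Introduction}

A basic question about the knot concordance group is which knots suffice to generate it. Natural candidates are knots that are simple in a three-dimensional sense, such as those of bounded unknotting number or bounded bridge number. Lower bounds for these quantities on a single concordance class do not answer the question, since one must exclude connected sums with arbitrarily many simple summands.

In the smooth category the answer comes from knot Floer homology. Wang studied the filtration by genus~\cite{Wa}, and Feller and Krcatovich suggested a filtration by braid index~\cite{FK}. The homomorphism $\varphi_j$ of Dai, Hom, Stoffregen and Truong~\cite{DHST} vanishes when $j$ exceeds the torsion order of knot Floer homology. This order is at most the unknotting number~\cite{AE} and is less than the bridge number~\cite{JMZ}. Hence no bound on either quantity gives a generating set of the smooth concordance group.

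The $\varphi_j$ are linearly independent already on topologically slice knots, and they do not descend to the topological concordance group, which we denote by~$\cC$. Let $\cU_m\subset\cC$ be the subgroup generated by knots of unknotting number at most~$m$. This gives an exhaustive filtration
\[
  \{0\}=\cU_0\subset\cU_1\subset\cU_2\subset\cdots\subset\cC .
\]
We consider two questions.
\begin{enumerate}
\item[(i)] Is $\cU_m=\cC$ for some $m$? More precisely, how large is $\cU_m/\cU_{m-1}$?
\item[(ii)] Is $\cC$ generated by knots of bounded bridge number, braid index or tunnel number?
\end{enumerate}
To our knowledge both have been open, and it was not known whether $\cU_1=\cC$.

We treat them together. Let $\Lambda=\Q[t^{\pm1}]$, and let $r(K)$ be the minimal number of generators of the rational Alexander module $\cA(K)$ over~$\Lambda$. Define $\cG_m\subset\cC$ to be the subgroup generated by all knots with $r(K)\le m$ and all fibered knots. Denote by $\{\cF_h\}$ the solvable filtration of Cochran, Orr and Teichner~\cite{COT1}.

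\begin{theoremalpha}\label{thm:main}
For each $m\ge1$ and $n\ge2$, there are knots $K_d$ and $K_d'$ $(d=1,2,\ldots)$ of unknotting number $m$ such that the knots $K_d\#-K_d'$ lie in $\cF_n$ and are linearly independent in $\cC/(\cG_{m-1}+\cF_{n.5})$.
\end{theoremalpha}

The unknotting number is at least $r(K)$~\cite{Na}. If the knot group has $q$ generators, then $\cA(K)\oplus\Lambda$ has $q$ generators by Fox calculus, and so $r(K)\le q-1$. The group of a knot with tunnel number at most $q-1$, or with bridge number or braid index at most $q$, has $q$ generators. Thus Theorem~\ref{thm:main} answers both questions.

\begin{corollaryalpha}
For each $m\ge1$, the group $\cU_m/\cU_{m-1}$ has infinite rank. Moreover, $\cC$ has infinite rank modulo the subgroup generated by all knots that are fibered or have at least one of unknotting number, bridge number, braid index and tunnel number at most~$m$.
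\end{corollaryalpha}

These statements imply their smooth counterparts, since the smooth concordance group surjects onto~$\cC$. We do not claim that every individual step of the filtration by bridge number is nontrivial.

\subsubsection*{Comparison with algebraic concordance}
Seifert forms cannot answer Question~(i). The following consequence of known realization results is proven in Section~\ref{sec:algebraic}.

\begin{propositionalpha}\label{prop:algebraic}
Knots of unknotting number one generate the algebraic concordance group. That is, $\cC=\cU_1+\cF_{0.5}$.
\end{propositionalpha}

\subsubsection*{Localized derived series}
Iterated satellites and the universal bound for $\rho$-invariants are established tools in the study of $\{\cF_h\}$; see \cite{CT,CHL1,Cha}. Cochran, Harvey and Leidy introduced derived series localized at polynomials to separate families of iterated satellites~\cite{CHL2}. Burke~\cite{Bu} and Vela~\cite{Ve} used polynomials in several variables to separate string link infections from simpler infections. Our argument builds on these ideas.

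The additional difficulty is that the generators of $\cG_{m-1}$ have arbitrary Alexander polynomials and no prescribed satellite structure. Their number is unbounded, and we have no control of their $\rho$-invariants. We therefore choose the localization after a hypothetical relation is given. It is chosen so that the kernel of the coefficient system on each of these generators stops changing after the metabelian stage. Their $\rho$-invariants then cancel exactly when two depths are compared.

\subsubsection*{Outline of the argument and of the paper}
In Section~\ref{sec:examples} we construct the examples and convert a linear relation into a 4-manifold. The examples contain a curve whose metabelian self-linking number is $-h^{-1}$, where the polynomial $h$ involves all $m$ generators of the Alexander module. In Section~\ref{sec:rho} we prove Theorem~\ref{thm:main}, assuming the existence of a suitable series. The series is constructed in Section~\ref{sec:series}. The main point there is that a knot with $r<m$ cannot contribute $h$ as a denominator.

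\section{Examples and a first reduction}\label{sec:examples}

\subsection{Solvability and self-linking numbers}
Manifolds are compact, oriented and topological. Write $M(K)$ for the zero surgery on $K$, so that $\cA(K)=H_1(M(K);\Lambda)$. Write $G^{(k)}$ for the derived series of a group~$G$.

A group $\Gamma$ is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. In this case $\Q\Gamma$ is an Ore domain \cite[Proposition~2.5]{COT1}, and we denote its skew field of fractions by~$\cK\Gamma$. A subgroup $H\subset\Gamma$ is PTFA too, and $\cK H\subset\cK\Gamma$. If $\pi_1M(K)\to\Gamma$ is nontrivial, then
\begin{equation}\label{eq:acyclic}
  H_*(M(K);\cK\Gamma)=0
\end{equation}
by \cite[Propositions~2.9 and~2.11]{COT1} and duality.

A knot $K$ lies in $\cF_{n.5}$ if $M(K)$ bounds an \emph{$(n.5)$-solution} $W$, as defined in~\cite{COT1}. We use the following consequences of the definition, where $\pi=\pi_1W$.
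\begin{enumerate}
\item[(W1)] The map $H_1(M(K))\to H_1(W)$ is an isomorphism.
\item[(W2)] There are $b_2(W)$ classes in $H_2(W;\Z[\pi/\pi^{(n)}])$ with intersection matrix $\left[\begin{smallmatrix}0&I\\ I&*\end{smallmatrix}\right]$.
\item[(W3)] For a nontrivial homomorphism of $\pi$ to a PTFA group $\Gamma$, the dimension of $H_2(W;\cK\Gamma)$ is $b_2(W)$ \cite[Proposition~4.3]{COT1}.
\end{enumerate}

Suppose $Y=M(K)$, $\phi\colon\pi_1Y\to\Gamma$ is nontrivial, $\Gamma$ is PTFA, and $z\subset Y$ is a based framed knot with $\phi(z)=1$. Let $Y_z$ be $Y\times I$ with a 2-handle attached along~$z$. By~\eqref{eq:acyclic}, there is a unique class $w\in H_2(Y_z;\cK\Gamma)$ whose image in $H_2(Y_z,Y;\cK\Gamma)$ is the core of the handle. Define the \emph{self-linking number}
\[
  \ell(z)=\lambda(w,w)\in\cK\Gamma,
\]
where $\lambda$ is the equivariant intersection form. A change of framing adds an integer to $\ell(z)$, and a change of base path conjugates it by an element of~$\Gamma$. When $\phi$ is the abelianization, $\ell(z)$ represents the Blanchfield pairing $\pm\Bl(z,z)\in\Q(t)/\Lambda$.

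\subsection{Construction of the examples}
Fix $m\ge1$ and $n\ge2$. For $d\ge1$, consider the twist knot with Alexander polynomial
\[
  \delta_d=dt-(2d-1)+dt^{-1}.
\]
It has unknotting number one. The $\delta_d$ have non-real roots on the unit circle, so they are irreducible over $\Q$, and they are pairwise coprime. We fix $d$ and omit it from the notation for now.

Let $S$ be the connected sum of $m$ copies of this twist knot. Take a loop in the commutator subgroup of the twist knot group that generates its Alexander module, and let $g_1,\ldots,g_m$ be its copies in the summands. They form a basis of $\cA(S)\cong(\Lambda/\delta)^m$. The field $\Lambda/\delta$ is imaginary quadratic, and its involution is complex conjugation. Hence for $x=\sum c_jg_j\ne0$ we have
\begin{equation}\label{eq:definite}
  \Bl(x,x)=\Big(\sum c_j\bar c_j\Big)\Bl(g_1,g_1)\ne0 .
\end{equation}

Choose $m$ crossing changes that turn $S$ into an unknot~$U$. They are supported in disjoint balls $B_1,\ldots,B_m$, which are thin neighborhoods of arcs. Represent $g_1,\ldots,g_m$ by an embedded wedge of circles $\Theta$ missing $S$ and the~$B_j$. Since the $g_j$ have linking number zero with $U$, the graph $\Theta$ is null-homotopic in $S^3\sm U$. So finger moves of $\Theta$ through itself turn it into a planar wedge in some ball $B\subset S^3\sm U$. By general position the arcs guiding the finger moves miss the~$B_j$. Thus the modified $\Theta$ still represents $g_1,\ldots,g_m$ in $S^3\sm S$.

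A thin neighborhood of $\Theta$ is now a boundary sum of $m$ unknotted solid tori in~$B$. Put an untwisted Whitehead curve in each, and let $\gamma$ be their connected sum. Then $\gamma$ is unknotted in~$B$. Undoing the $m$ clasps gives a null-homotopy of $\gamma$ in $S^3\sm S$ whose double point loops are $g_1,\ldots,g_m$. We choose the clasps so that these double points are negative. This is a variant of Levine's construction of knots with prescribed Alexander polynomial~\cite{Le}.

Let $R\subset S^3$ be the image of $S$ after $+1$ surgery on~$\gamma$, and let $\eta$ be a meridian of~$\gamma$. The curve $\eta$ is unknotted after the surgery. We also regard the $g_j$ as loops in $M(R)$.

\begin{lemma}\label{lem:R}\leavevmode
\begin{enumerate}
\item The curve $\eta$ lies in $\pi_1(S^3\sm R)^{(2)}$. The module $\cA(R)\cong(\Lambda/\delta)^m$ has basis $g_1,\ldots,g_m$, and $\Bl(x,x)\ne0$ for every nonzero $x\in\cA(R)$.
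\item Let $\phi$ be a nontrivial homomorphism of $\pi_1M(R)$ to a metabelian PTFA group, and let $x_j=\phi(g_j)$. For a suitable framing and base path, $\ell(\eta)=-h^{-1}$, where
\begin{equation}\label{eq:h}
  h=2m+1-\sum_{j=1}^m(x_j+x_j^{-1}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the trace of the surgery from $M(S)$ to $M(R)$. Since $\gamma$ is null-homotopic, $V\simeq M(S)\vee S^2$. The null-homotopy and the core of the handle form a sphere $e$ with
\[
  \lambda(e,e)=2m+1-\sum_j(g_j+g_j^{-1}).
\]
Here the constant term is determined by the augmentation, which is the framing~$+1$.

Over $\Z[t^{\pm1}]$ we have $\lambda(e,e)=1$. Hence $e$ generates $H_2(V,M(R);\Z[t^{\pm1}])$, which is the free module on the cocore. It follows that $M(R)\to V$ induces an isomorphism on $H_1(-;\Z[t^{\pm1}])$, and that the boundary $\eta$ of the cocore is zero in the integral Alexander module of~$R$. Thus $\eta\in\pi_1(S^3\sm R)^{(2)}$ and $\cA(R)\cong\cA(S)$. If $z$ is a null-homologous knot disjoint from $\gamma$, the surgery changes $\ell(z)\in\Q(t)$ by $-c\bar c$, where $c$ is the equivariant linking number of $z$ and~$\gamma$. Since $\gamma$ is null-homotopic, $c\in\Lambda$. So (1) follows from~\eqref{eq:definite}.

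The kernel of $\pi_1M(R)\to\pi_1V$ is normally generated by $\eta$, so the homomorphism $\phi$ in (2) extends over~$V$. Attach a 2-handle to $V$ along $\eta$, framed by the meridian disk of~$\gamma$. This disk and the core form a sphere $f$ with $\lambda(f,f)=0$ and $\lambda(e,f)=1$, for a suitable base path. The classes $e$ and $f$ are a basis of the second homology over the skew field. The class $w$ defining $\ell(\eta)$ is supported outside $V$, so it is orthogonal to $e$, and its $f$-coordinate is~$1$. Therefore $\ell(\eta)$ is the Schur complement of $h$ in $\left[\begin{smallmatrix}h&1\\ 1&0\end{smallmatrix}\right]$, which is $-h^{-1}$.
\end{proof}

For a knot $Q$ and an unknotted curve $\beta$ in its complement, let $Q(\beta,J)$ be the satellite knot obtained by replacing a tubular neighborhood of $\beta$ with the exterior of $J$, the meridian of $J$ being glued to the preferred longitude of~$\beta$.

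Let $P$ be the trefoil, and let $\alpha$ be a linking circle of a band of its genus one Seifert surface. Then $\alpha$ generates $\cA(P)$, and so $\Bl(\alpha,\alpha)\ne0$. Let $(P_k,\alpha_k)$ be copies of $(P,\alpha)$ for $3\le k\le n$, and put $\alpha_2=\eta$. Define
\[
  K(J)=R\big(\alpha_2,P_3(\alpha_3,\ldots,P_n(\alpha_n,J)\cdots)\big),
\]
which means $R(\eta,J)$ when $n=2$. Let $K'=K(\text{unknot})$.

For each closed 3-manifold $Y$, there is a constant $C_Y$ bounding the absolute values of all Cheeger-Gromov invariants of $Y$ (see Section~\ref{sec:rho}). Let $\rho_0(J)$ be the average over the unit circle of the Levine-Tristram signature function of~$J$. Take $J$ to be a connected sum of an even number of right-handed trefoils, so many that
\begin{equation}\label{eq:large}
  |\rho_0(J)|>2\big(C_{M(R)}+(n-2)C_{M(P)}+C_{M(K')}\big).
\end{equation}
Set $K=K(J)$. These are the knots $K_d$ and $K_d'$ of Theorem~\ref{thm:main}.

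\begin{lemma}\label{lem:examples}
Both $K$ and $K'$ have unknotting number $m$ and Alexander module $(\Lambda/\delta)^m$, and $K\#-K'\in\cF_n$.
\end{lemma}

\begin{proof}
Satellite operations of winding number zero preserve the Alexander module. So both modules are $(\Lambda/\delta)^m$, and the unknotting numbers are at least~$m$. The surgery and the satellite operations take place near $\Theta$, away from the~$B_j$, so the $m$ crossing changes can still be made. They produce the knot obtained from $U$ by the same operations. These replace the ball $B\subset S^3\sm U$ by another ball, so the result is an unknot.

We have $K=K'(\alpha_n,J)$. Since $\eta\in\pi_1(S^3\sm R)^{(2)}$, $\alpha\in\pi_1(S^3\sm P)^{(1)}$, and each companion group is normally generated by its meridian, induction gives $\alpha_n\in\pi_1(S^3\sm K')^{(n)}$. Thus $K\#-K'$ arises from the slice knot $K'\#-K'$ by a satellite operation along a curve in the $n$th derived subgroup, with a companion of Arf invariant zero. Such a knot is $n$-solvable by \cite[Proposition~3.1]{COT2}.
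\end{proof}

\subsection{A 4-manifold from a linear relation}\label{sec:X}
Suppose that a nontrivial linear combination of the knots $K_d\#-K_d'$ lies in $\cG_{m-1}+\cF_{n.5}$. After changing the overall sign, some coefficient $a$ is positive. Fix the corresponding $d$ and use the above notation for it. Then there are knots $L_1,\ldots,L_s$ for which
\[
  N=aK\,\#\,a(-K')\,\#\,L_1\,\#\cdots\#\,L_s
\]
is $(n.5)$-solvable, and each $L_i$ is of one of the following types.
\begin{enumerate}
\item[(I)] The $\delta$-primary part of $\cA(L_i)$ is generated by $m-1$ elements.
\item[(II)] $L_i$ is fibered.
\end{enumerate}
Note that the examples with other values of $d$ are of type~(I), since their $\delta$-primary parts vanish. Let $W$ be an $(n.5)$-solution for~$N$.

We split $M(N)$ into pieces by the standard cobordisms of \cite[Section~2]{CHL1}. For a satellite $Q(\beta,Q')$, glue $M(Q)\times I$ to $M(Q')\times I$, identifying a neighborhood of $\beta$ with the surgery solid torus. This gives a cobordism from $M(Q(\beta,Q'))$ to $M(Q)\sqcup M(Q')$. A connected sum is the case where $\beta$ is a meridian. Stacking these, we obtain a cobordism $E$ from $M(N)$ to the disjoint union of the $M(L_i)$ and $a$ copies of
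\[
  M(R)\sqcup M(P_3)\sqcup\cdots\sqcup M(P_n)\sqcup M(J)\sqcup M(-K').
\]
Define $X=W\cup_{M(N)}E$ and $G=\pi_1X$.

Up to homotopy, $E$ is assembled from the components of $\partial X$ along a rooted tree. Each component other than the root is attached by identifying its meridian with a curve in its parent. In particular $H_1(X)\cong\Z$ is generated by the meridian of any of $R$, $-K'$ and~$L_i$. Also, in each of the $a$ copies, the meridian of $P_k$ is freely homotopic to $\alpha_{k-1}$, and that of $J$ to~$\alpha_n$. We choose base paths to the boundary components, and use the same symbol for a homomorphism of $G$ and its restrictions.

\begin{lemma}\label{lem:X}
Let $\phi\colon G\to\Gamma$ be a nontrivial homomorphism to a PTFA group.
\begin{enumerate}
\item The map $H_2(\partial X)\to H_2(E)$ is onto with coefficients in $\cK\Gamma$ and in~$\Q$.
\item If $\Gamma^{(n)}=1$, there are classes $e_j\in H_2(X;\Q\Gamma)$ whose intersection matrix is invertible over $\Q\Gamma$, and which span $H_2(X;\cK\Gamma)$ modulo the image of $H_2(\partial X;\cK\Gamma)$.
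\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the meridian of a component $Y$ of $\partial X$. The map $H_1(\mu;\cK\Gamma)\to H_1(Y;\cK\Gamma)$ is injective. Indeed, its source vanishes if $\phi(\mu)\ne1$, and otherwise $\phi$ is trivial on~$\pi_1Y$. In the Mayer-Vietoris sequence
\[
  H_2(\partial X)\to H_2(E)\to\bigoplus H_1(\mu)\to\bigoplus H_1(Y)
\]
of the tree, the last map is therefore injective, by induction starting from the leaves. The same argument works over~$\Q$. This proves~(1).

A PTFA quotient of $G$ is either trivial or maps onto $H_1(X)=\Z$, so $\phi$ is nontrivial on~$\pi_1M(N)$. By~\eqref{eq:acyclic}, $H_2(X;\cK\Gamma)=H_2(W;\cK\Gamma)\oplus H_2(E;\cK\Gamma)$. Let the $e_j$ be the images of the classes in~(W2). Their intersection matrix is invertible, so they form a basis of $H_2(W;\cK\Gamma)$ by~(W3). Now (2) follows from~(1).
\end{proof}

\section{Comparison of Cheeger-Gromov invariants at two depths}\label{sec:rho}

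Write $\rho(Y,\phi)$ for the Cheeger-Gromov invariant of a closed 3-manifold $Y$ and a homomorphism $\phi$ of its fundamental group. We use the following known properties.

\smallskip\noindent\textbf{Signature defect.}
If $Y=\partial Z$ and $\phi$ extends over $Z$, then $\rho(Y,\phi)$ is the $L^2$-signature of $Z$ minus its ordinary signature. For a PTFA group $\Gamma$, the $L^2$-signature is computed from the intersection form over~$\cK\Gamma$. The value $\rho(Y,\phi)$ depends only on $Y$ and $\Ker\phi$, and it is zero for trivial~$\phi$. See \cite[Section~5]{COT1}.

\smallskip\noindent\textbf{Infinite cyclic image.}
If $\phi$ has infinite cyclic image, then $\rho(M(J),\phi)=\rho_0(J)$ \cite[Proposition~5.1]{COT2}.

\smallskip\noindent\textbf{Universal bound.}
There is a constant $C_Y$ with $|\rho(Y,\phi)|\le C_Y$ for all~$\phi$ \cite{CG}.

\smallskip\noindent\textbf{Vanishing.}
If $\Gamma$ is PTFA with $\Gamma^{(n+1)}=1$, and $\phi\colon\pi_1M(N)\to\Gamma$ extends over an $(n.5)$-solution, then $\rho(M(N),\phi)=0$ \cite[Theorem~4.2]{COT1}.

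\smallskip
The coefficient systems are provided by the next theorem.

\begin{theorem}\label{thm:series}
There are normal subgroups $G^{(1)}=G_1\supset G_2\supset\cdots\supset G_{n+1}$ of $G$, with each $G_k/G_{k+1}$ torsion-free abelian, satisfying the following for $2\le k\le n$.
\begin{enumerate}
\item[(a)] For each $i$, the preimages of $G_2$ and $G_{k+1}$ in $\pi_1M(L_i)$ are equal.
\item[(b)] Each of the $a$ copies of $\alpha_k$ lies in $G_k\sm G_{k+1}$.
\end{enumerate}
\end{theorem}

Write $\phi_k\colon G\to\Gamma_k=G/G_k$ for the projection. The group $\Gamma_k$ is PTFA and $\Gamma_k^{(k)}=1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:examples}, it remains to show that the relation assumed in Section~\ref{sec:X} is impossible. Let $\phi$ be $\phi_2$ or~$\phi_{n+1}$. By Lemma~\ref{lem:X}(1), both the twisted and the ordinary intersection forms of $E$ vanish. The signature defect formula and the vanishing theorem give
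\begin{equation}\label{eq:sum}
  \sum_{Y\subset\partial X}\rho(Y,\phi)=\rho(M(N),\phi)=0,
\end{equation}
where the sum is over the components of $\partial X$.

Subtract the two instances of~\eqref{eq:sum}. By (a), $\phi_2$ and $\phi_{n+1}$ have the same kernel on $\pi_1M(L_i)$, so the terms for $M(L_i)$ cancel. By (b), the meridian of each copy of $J$ lies in $G_n\sm G_{n+1}$. Hence $\phi_2$ is trivial on $\pi_1M(J)$, while $\phi_{n+1}$ has infinite cyclic image on it. So the copies of $M(J)$ contribute $a\rho_0(J)$ to the difference. Applying the universal bound to the remaining terms, we obtain
\[
  a|\rho_0(J)|\le 2a\big(C_{M(R)}+(n-2)C_{M(P)}+C_{M(K')}\big).
\]
This contradicts~\eqref{eq:large}. Only Theorem~\ref{thm:series} remains to be proven.
\end{proof}

\section{Construction of the series}\label{sec:series}

Put $G_1=G^{(1)}$, so that $\Gamma_1=\Z$. Given $G_k$ with $k\le n$, we will choose a subring $\cR_k\subset\cK\Gamma_k$ that contains $\Q\Gamma_k$ and is closed under the involution. We then define
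\begin{equation}\label{eq:series}
  G_{k+1}=\Ker\big\{G_k\to G_k/[G_k,G_k]=H_1(X;\Z\Gamma_k)\to H_1(X;\cR_k)\big\}.
\end{equation}
The last map is $\Z\Gamma_k$-linear, so $G_{k+1}$ is normal in~$G$. The quotient $T_{k+1}=G_k/G_{k+1}$ embeds in a rational vector space, so it is torsion-free abelian.

If $H_1(M(L_i);\cR_k)=0$, then every loop in $M(L_i)$ that lies in $G_k$ also lies in~$G_{k+1}$. Thus (a) requires $\cR_k$ to be large enough. On the other hand, (b) requires it to be small enough, as we explain next.

\subsection{A criterion for a curve to survive}
The following is a form of the isotropy of kernels for higher-order Blanchfield pairings \cite{COT1,CHL1}. We give a direct proof, since our rings need not be Ore localizations.

\begin{lemma}\label{lem:survive}
Let $k\le n$, and let $Y$ be a component of $\partial X$ on which $\phi_k$ is nontrivial. Let $z\subset Y$ be a knot lying in~$G_k$. If $\ell(z)\notin\cR_k$, then $z\notin G_{k+1}$.
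\end{lemma}

\begin{proof}
Write $\cR=\cR_k$ and $\cK=\cK\Gamma_k$, and suppose $[z]=0$ in $H_1(X;\cR)$. Let $X^+=X\cup_YY_z$. By the exact sequence of $(X^+,X)$, some $v\in H_2(X^+;\cR)$ maps to the core of the 2-handle. Over $\cK$ we have $v=w+u$, where $w$ is the class defining $\ell(z)$ and $u$ comes from $H_2(X;\cK)$. Since $w$ is supported in $Y_z$, it is orthogonal to every class from~$X$.

By Lemma~\ref{lem:X}(2), $u$ is a linear combination of the $e_j$ plus a class from $\partial X$. The latter is also orthogonal to every class from~$X$. We have $\lambda(u,e_j)=\lambda(v,e_j)\in\cR$, and the intersection matrix of the $e_j$ is invertible over~$\Q\Gamma_k$. Hence the coefficients of the linear combination lie in $\cR$, and $\lambda(u,u)\in\cR$. It follows that $\ell(z)=\lambda(v,v)-\lambda(u,u)\in\cR$.
\end{proof}

\subsection{The metabelian stage}
Take $\cR_1=\Lambda$, and write $\cB=H_1(X;\Lambda)$. Then $T:=T_2$ is a subgroup of $\cB$, and $\Gamma_2=T\rtimes\langle t\rangle$.

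For each copy of $M(R)$, the map $\cA(R)\to\cB$ is injective. Indeed, a nonzero element has a nonzero integer multiple represented by a knot~$z$. By Lemma~\ref{lem:R}(1), $\ell(z)\notin\Lambda$, so $z\notin G_2$ by Lemma~\ref{lem:survive}. Consequently the elements $x_j=\phi_2(g_j)$ are linearly independent over $\Q$ and generate a submodule of $\cB$ isomorphic to $(\Lambda/\delta)^m$.

For $L_i$ of type~(I), let $\cB_i\subset\cB$ be the image of $\cA(L_i)$. Let $\Sigma\subset\Q T$ be the multiplicative set generated by the nonzero elements of all the rings $\Q[T\cap\cB_i]$, and put $\cO=\Sigma^{-1}\Q T\subset\cK T$. The ring $\cO$ is invariant under the involution and under conjugation by~$t$.

Each element of $\cK\Gamma_2$ has an expansion in each of the skew Laurent series fields $\cK T((t))$ and $\cK T((t^{-1}))$. Define $\cR_2$ to be the set of elements for which both expansions have all their coefficients in~$\cO$. This is a subring containing~$\Q\Gamma_2$. It is closed under the involution, which interchanges the two expansions.

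\begin{lemma}\label{lem:kill}
$H_1(M(L_i);\cR_2)=0$ for every~$i$.
\end{lemma}

\begin{proof}
Suppose $L_i$ is of type~(I), and let $H$ be the image of $\pi_1M(L_i)$ in~$\Gamma_2$. Since $H\cap T\subset\cB_i$, the highest and lowest $t$-coefficients of a nonzero element of $\Q H$ are elements of $\Sigma$ multiplied by elements of~$T$. They are units of $\cO$, so the element is invertible in~$\cR_2$. Thus $\cK H\subset\cR_2$. The chain complex of $M(L_i)$ over the skew field $\cK H$ is acyclic by~\eqref{eq:acyclic}, hence contractible. It remains contractible over~$\cR_2$.

Suppose $L_i$ is fibered. Its group has a presentation with generators $\mu,y_1,\ldots,y_q$ and relations $\mu y_j\mu^{-1}=f(y_j)$, where $f$ is an automorphism of the free commutator subgroup. The Fox Jacobian of the relators with respect to the $y_j$ is $\mu I-F$, where $F=(\partial f(y_j)/\partial y_l)$. By the chain rule, $F$ is invertible over~$\Q T$. As $\mu$ has degree one in $t$, geometric series show that $\mu I-F$ and $\mu-1$ are invertible over both $\cO((t))$ and $\cO((t^{-1}))$. So they are invertible over $\cK\Gamma_2$, with inverses defined over~$\cR_2$. Hence the presentation complex is acyclic over~$\cR_2$. Its first homology surjects onto $H_1(M(L_i);\cR_2)$, which therefore vanishes.
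\end{proof}

The bound on the number of generators is used only in the next lemma.

\begin{lemma}\label{lem:h}
For each copy of $M(R)$, the element $h\in\Q T$ in~\eqref{eq:h} satisfies $h^{-1}\notin\cR_2$.
\end{lemma}

\begin{proof}
Suppose $h^{-1}\in\cR_2$. Since $h^{-1}\in\cK T$ is its own expansion, it lies in~$\cO$. Thus $h$ divides an element of~$\Sigma$. This divisibility holds in the group ring of a finitely generated subgroup of $T$, which is a unique factorization domain. As $h$ is not a unit, it has a prime factor $p$, and $p$ divides some nonzero $\sigma\in\Q[T\cap\cB_i]$ with $L_i$ of type~(I).

The $\delta$-primary part of $\cB_i$ is generated by $m-1$ elements, and so is each of its submodules, since $\Lambda$ is a principal ideal domain. Hence $\cB_i$ does not contain all the~$x_j$. Choose a $\Q$-linear map $\psi\colon\cB\to\Q$ that vanishes on $\cB_i$ but not on all the $x_j$, and grade $\Q T$ by~$\psi$. A divisor of a nonzero homogeneous element is homogeneous. Since $\sigma$ is homogeneous, so is $p$, and therefore $p$ divides every homogeneous component of~$h$.

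The component of degree zero is nonzero, and is supported in the $\Q$-span $V_0$ of the $x_j$ with $\psi(x_j)=0$. The component of top degree is supported in the $\Q$-span $V_1$ of the remaining~$x_j$. A divisor of a nonzero element supported in a subspace is supported in a translate of that subspace, as one sees by grading with functionals vanishing on the subspace. So the support of $p$ lies in a translate of $V_0$ and in a translate of~$V_1$. Since $V_0\cap V_1=0$, the support is a single point and $p$ is a unit. This is a contradiction.
\end{proof}

Lemma~\ref{lem:kill} gives (a) for $k=2$. By Lemma~\ref{lem:R}, $\alpha_2=\eta$ lies in $G^{(2)}\subset G_2$ and $\ell(\eta)=-h^{-1}$. So Lemmas~\ref{lem:h} and~\ref{lem:survive} give (b) for $k=2$.

\subsection{The higher stages}
Suppose $A$ is a torsion-free abelian normal subgroup of a group $\Gamma$, and $\Gamma/A$ is PTFA. For a subgroup $D$ with $A\subset D\subset\Gamma$, let $\cR(D)\subset\cK D$ be the subring generated by $\Q D$ and the skew fields $\cK H$, where $H$ ranges over all subgroups of $D$ with $H\cap A=1$. It is closed under the involution.

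\begin{lemma}\label{lem:regular}
$\cR(\Gamma)\cap\cK A=\Q A$.
\end{lemma}

\begin{proof}
First let $D'$ be a normal subgroup of $D$ containing $A$, with $D/D'$ infinite cyclic and generated by the class of $s\in D$. We claim that
\begin{equation}\label{eq:descent}
  \cR(D)\cap\cK D'\subset\cR(D').
\end{equation}
Embed $\cK D$ in the skew Laurent series field $\cK D'((s))$. Conjugation by $s$ preserves $\cR(D')$, so $\cR(D')((s))$ is a subring, and it contains~$\Q D$. Let $H\subset D$ satisfy $H\cap A=1$, and let $p\in\Q H$ be nonzero. The part of $p$ of lowest degree in $s$ is $p_0g$, where $g\in H$ and $0\ne p_0\in\Q[H\cap D']$. Since $p_0$ is a unit of $\cR(D')$, the element $p$ is invertible in $\cR(D')((s))$. Thus $\cR(D)\subset\cR(D')((s))$, and \eqref{eq:descent} follows by taking constant terms.

Now choose a normal series $\Gamma=D_0\supset\cdots\supset D_q=A$ with torsion-free abelian quotients, and suppose $f\in\cR(D_j)\cap\cK A$ with $j<q$. An expression for $f$ involves only finitely many group elements. So $f\in\cR(D)$ for some $D$ between $D_{j+1}$ and $D_j$ with $D/D_{j+1}\cong\Z^b$ for some~$b$. Applying \eqref{eq:descent} $b$ times gives $f\in\cR(D_{j+1})$. By induction, $\cR(\Gamma)\cap\cK A\subset\cR(A)=\Q A$. The reverse inclusion is clear.
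\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
We have constructed $G_1$, $G_2$ and $G_3$, and verified (a) and (b) for $k=2$. Let $3\le k\le n$, and assume (a) and (b) for~$k-1$. Apply the above definition with $\Gamma=\Gamma_k$ and $A=T_k=G_{k-1}/G_k$. Put $\cR_k=\cR(\Gamma_k)$, and define $G_{k+1}$ by~\eqref{eq:series}.

Let $H$ be the image of $\pi_1M(L_i)$ in~$\Gamma_k$. A loop in $M(L_i)$ lying in $G_{k-1}\subset G_2$ lies in $G_k$, by (a) for~$k-1$. So $H\cap T_k=1$, and $\cK H\subset\cR_k$. As in Lemma~\ref{lem:kill}, it follows from \eqref{eq:acyclic} that $H_1(M(L_i);\cR_k)=0$. This proves (a) for~$k$.

Consider a copy of $M(P_k)$. Its meridian is freely homotopic to $\alpha_{k-1}$, so it maps to a nontrivial element $x\in T_k$, by (b) for~$k-1$. Since the meridian normally generates $\pi_1M(P_k)$ and $T_k$ is abelian and normal, $\phi_k$ factors through $H_1(M(P_k))$ on this component. Hence $\alpha_k\in G_k$ and $\ell(\alpha_k)=f(x)$, where $f\in\Q(t)$ represents $\pm\Bl(\alpha,\alpha)\ne0$. In particular $f\notin\Lambda$.

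Decomposing $\Q T_k$ according to the cosets of $\langle x\rangle$ shows that $\Q T_k\cap\Q(x)=\Q[x^{\pm1}]$. So $f(x)$ lies in $\cK T_k$ but not in~$\Q T_k$. By Lemma~\ref{lem:regular}, $\ell(\alpha_k)\notin\cR_k$, and Lemma~\ref{lem:survive} gives $\alpha_k\notin G_{k+1}$. This proves (b) for $k$ and completes the induction.
\end{proof}

\section{Generation of the algebraic concordance group}\label{sec:algebraic}

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
Let $K$ be a knot of unknotting number~$u$. By \cite[Theorem~1.1]{BF}, its Blanchfield pairing is presented by a hermitian $u\times u$ matrix $F(t)$ over $\Z[t^{\pm1}]$ such that $F(1)$ is diagonal with entries~$\pm1$. Let $\Delta_0=1,\Delta_1,\ldots,\Delta_u$ be the leading principal minors of~$F(t)$. They are symmetric and satisfy $\Delta_j(1)=\pm1$. Over $\Q(t)$, the matrix $F(t)$ is congruent to the diagonal matrix with entries $f_j=\Delta_{j-1}\Delta_j$.

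By Kondo's theorem~\cite{Ko}, $f_j$ is, up to sign, the Alexander polynomial of a knot $Q_j$ of unknotting number one. The Blanchfield pairing of $Q_j$ is presented by a $1\times1$ hermitian matrix, which must be $(\pm f_j)$. After replacing $Q_j$ by $-Q_j$ if necessary, the sign is positive.

The Witt class of a linking form over $\Lambda$ depends only on the congruence class over $\Q(t)$ of a hermitian presentation matrix. So $K$ and $Q_1\#\cdots\#Q_u$ have Witt equivalent rational Blanchfield pairings, and hence they are algebraically concordant~\cite{Ke}. Since $\cF_{0.5}$ is the subgroup of algebraically slice knots~\cite{COT1}, we conclude that $K\in\cU_1+\cF_{0.5}$.
\end{proof}

\end{document}
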